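\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rnn}{\R_{\ge 0}}
\newcommand{\F}{\mathbb F}
\newcommand{\sbits}{\{-1,1\}}
\newcommand{\inst}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\pE}{\tilde{\mathbb E}}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sa}{SA}
\DeclareMathOperator{\sos}{SOS}
\DeclareMathOperator{\Acc}{Acc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
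\newcommand{\maxcut}{\textsc{Max Cut}}
\newcommand{\maxsat}{\textsc{Max 3-Sat}}
\newcommand{\maxxor}{\textsc{Max 3-Xor}}
\newcommand{\maxpi}{\textsc{Max}\text{-}\Pi}

\title{\bfseries Approximating CSPs requires linear programs\\
nearly as large as Sherali--Adams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We transfer Sherali--Adams lower bounds for boolean constraint satisfaction
problems to arbitrary linear programming relaxations, with the optimal exponent
and with only a constant-factor increase in the number of variables. If $d$ rounds
of Sherali--Adams overshoot a target value by $\eta$ on an instance with $m$
variables, then a linear program that meets the target on every copy of that
instance among $n\ge 200m$ variables has at least $\eta^2(n/200m)^{d+1}$
inequalities. The main step is a lifting theorem for nonnegative rank that uses a
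gadget of constant size.

One consequence is that beating $\frac78$ for \maxsat{} by a constant takes linear
programs of size $2^{\Omega(n)}$. A related argument gives the same bound for
semidefinite programs.
\end{abstract}

\section{Introduction}\label{sec:intro}

A linear programming (LP) relaxation replaces the solutions of a combinatorial
problem by a polyhedron containing them. For constraint satisfaction problems
(CSPs) there is a standard choice. The $d$-round Sherali--Adams relaxation
\cite{SA90} has $O(n^d)$ inequalities, and for many problems we know how large $d$
must be to reach a given approximation. How much can be saved by choosing some
other polyhedron?

Chan, Lee, Raghavendra, and Steurer \cite{CLRS13} showed that in the polynomial
range the savings are limited: for fixed $d$, an integrality gap for $d$ rounds
persists for all LPs of size $n^{d/2}$. Kothari, Meka, and Raghavendra
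\cite{KMR17} obtained a theorem that remains effective when $d$ is large. For some
constants $h>0$ and $H>1$, a gap for $d$ rounds on $m$ variables rules out LPs of
size $m^{hd}$ on $m^H$ variables. Two losses remain in these results. The exponent
of the size is off by a constant factor, and the hard instance has to be hidden
among polynomially more variables. Because of the second loss, a lower bound of
$\Omega(n)$ rounds yields only size $2^{\Omega(n^{1/H})}$.

We remove both losses. Let $\inst_0$ be any boolean CSP instance on $m$ variables,
and let $\sa_d(\inst_0)$ be its $d$-round value. We prove that every LP relaxation
$\cL$ with $R$ inequalities, for instances on $n\ge200m$ variables, satisfies
\begin{equation}\label{eq:intro}
 \cL(\inst)\ \ge\ \sa_d(\inst_0)-\sqrt{R\,\Big(\frac{200m}{n}\Big)^{d+1}}
\end{equation}
on some relabeled copy $\inst$ of $\inst_0$. The only condition on $d$ is that it
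be at least the arity of the constraints.

For fixed $m$ and $d$, this says that improving on $d$ rounds takes
$\Omega(n^{d+1})$ inequalities, which is the price of one more round. At the other
extreme we may take $n=400m$. Then an LP of size $R$ is matched, up to an
arbitrarily small constant error, by $O(\log R)$ rounds on $n/400$ variables. So
LPs of size $2^{O(n^\gamma)}$ are no stronger than $O(n^\gamma)$ rounds, for the
same $\gamma$, and this holds for every boolean CSP. Known Sherali--Adams gaps now
show that an LP must have size $2^{\Omega(n)}$ to beat $\frac78$ for \maxsat{}, or
$\frac12$ for \maxxor{}, by a constant. This is optimal, and to our knowledge the
best previous bound was $2^{\Omega(n/\log^2n)}$, due to Kothari and Lin
\cite{KL26}.

The proof rests on a fact about communication rectangles. Under an inner product
gadget on seven bits, every rectangle induces an \emph{exact} nonnegative
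combination of conjunctions, whose weights decay exponentially with their width.
The number of coordinates does not enter the estimate.

\medskip
Section~\ref{sec:outline} sketches the argument for \maxcut{}, and
Section~\ref{sec:background} fixes the model. Section~\ref{sec:LPs} proves
\eqref{eq:intro}, along with constant-gadget lifting theorems for nonnegative rank
and for nondeterministic communication. Section~\ref{sec:sdp} extends the
$2^{\Omega(n)}$ bounds to semidefinite programs (SDPs). Open questions are
collected in Section~\ref{sec:conclusion}.

\subsection{History and context}

\paragraph{Extended formulations.}
Yannakakis \cite{Yan91} identified the size of an LP formulation with the
nonnegative rank of a slack matrix. Exponential lower bounds without symmetry
assumptions were later proved for the cut polytope \cite{FMPTW12} and the matching
polytope \cite{Rot14}, and the framework was adapted to approximation in
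\cite{BFPS12}. We use the model of \cite{CLRS13}, as well as their plan of
planting a small instance and applying its Sherali--Adams solution to the
resulting factorization.

\paragraph{LP and SDP hierarchies.}
Linear round lower bounds are known for \maxxor{} and \maxsat{}
\cite{Gri01,Sch08}, and for all predicates that support a pairwise uniform
distribution \cite{BGMT12,BCK15}. For \maxcut{}, beating $\frac12$ by a small
constant takes a number of Sherali--Adams rounds that is a small power of $n$
\cite{CMM09,HST20}.

Lee, Raghavendra, and Steurer \cite{LRS15} related general SDPs to the
sum-of-squares hierarchy. Kothari and Lin \cite[Theorem~1.11]{KL26} recently showed
that a constant gap for degree-$d$ sum-of-squares on $m$ variables forces SDP size
$2^{-O(m)}\big(n/(m\log^2d)\big)^{d/8}$ on $n$ variables. This is the source of
the $2^{\Omega(n/\log^2 n)}$ bound above. It does not apply to gaps that hold only
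for Sherali--Adams, such as those for \maxcut{}.

\paragraph{Lifting with small gadgets.}
G\"o\"os, Lovett, Meka, Watson, and Zuckerman \cite{GLMWZ16} proved that
rectangles are approximately nonnegative combinations of conjunctions, for an
inner product gadget on $\Theta(\log m)$ bits. The analysis in \cite{KMR17}
refines the error terms enough to handle exact nonnegative rank, again with
$\Theta(\log m)$ bits. Reducing the gadget to constant size is a well-known
problem; see \cite{BK23}. Constant gadgets were known to work for algebraic
measures such as approximate degree \cite{She11} and for particular outer
functions \cite{GJW18}. Pabbaraju \cite{Pab26} recently proved a constant-gadget
nondeterministic lifting theorem for one family of DNFs. Our gadget is essentially
the one in \cite{KMR17}, and our theorems hold for all outer functions.

The method closest to ours appears in OpenAI's exponential lower bound for
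semidefinite lifts of the matching polytope \cite{OAI26}. That proof processes
constant-size blocks one at a time while controlling a second-moment potential, in
the manner of the usual inductive proof of hypercontractivity. It works on one
side of the factorization, produces sums of squares, and loses a factor
$2^{O(m)}$. Our induction in Section~\ref{sec:LPs} has the same shape, but it
splits both sides at once, produces conjunctions, and loses nothing.
Section~\ref{sec:sdp} uses the potential of \cite{OAI26} itself.

\subsection{Outline: \maxcut}\label{sec:outline}

Fix a graph $G_0$ on $m$ vertices, and let $G_0(z)$ be the fraction of its edges
cut by $z\in\sbits^m$. Suppose that an LP for $n$-vertex graphs has $R$
inequalities and gives value at most $c$ to every copy of $G_0$. We would like to
conclude that $\sa_d(G_0)$ is not much larger than $c$.

\medskip\noindent{\bf From an LP to rectangles.}
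Arrange the $n$ vertices in $m$ blocks, each indexed by a set $X$. A point
$x\in X^m$ selects one vertex from every block, and hence a copy of $G_0$. Given a
gadget $g:X\times X\to\sbits$, a point $y\in X^m$ defines a cut, which puts vertex
$x_i$ of block $i$ on side $g(x_i,y_i)$. By Farkas' lemma, up to a harmless term,
\[
 c-G_0\big(g(x_1,y_1),\dots,g(x_m,y_m)\big)=\sum_{t=1}^R A_t(x)B_t(y),
 \qquad A_t,B_t\ge0 .
\]
Now average over all $(x,y)$ for which the gadgets output a given string $z$. The
left side becomes $c-G_0(z)$. We show that the $t$-th term on the right becomes a
nonnegative combination of conjunctions in $z$. Those of width greater than $d$
have total weight at most $\lambda^{-(d+1)}\|A_t\|\|B_t\|$, where
$\lambda\approx\sqrt{|X|}$. A Sherali--Adams solution is nonnegative on narrow
conjunctions and at least $-1$ on wide ones, and \eqref{eq:intro} follows.

\medskip\noindent{\bf From rectangles to conjunctions.}
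In a single coordinate, the average of $A(x)B(y)$ is a mixture of expressions
$pq+zuv$. Here $p$ and $u$ depend only on $A$, while $q$ and $v$ depend only on
$B$, and the biases $u,v$ are typically small. The term $|uv|+zuv$ is a multiple
of a literal. What is left, $pq-|uv|$, is nonnegative, but to continue with the
next coordinate we need it to be a sum of nonnegative products. It is:
\[
 pq-|uv|=\tfrac12(p+|u|)(q-|v|)+\tfrac12(p-|u|)(q+|v|).
\]
This splitting raises the squared norms of the two sides by only $u^2$ and $v^2$.
The literal costs $O(u^2)$ and $O(v^2)$ as well, since its coefficient is a product
of two biases. Bessel's inequality pays for all of these second-order terms, even
when the literal is charged $\lambda$ times over. Hence no loss accumulates over
the $m$ coordinates.

\medskip\noindent{\bf An example.}
A triangle has maximum cut $\frac23$ and two-round value $1$. By \eqref{eq:intro},
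an LP with $o(n^3)$ inequalities gives value at least $1-o(1)$ to some triangle.
The $O(n^3)$ triangle inequalities of the standard relaxation therefore cannot be
replaced by anything asymptotically smaller.

\section{Background}\label{sec:background}

Finite sets carry the uniform probability measure, and $\|A\|=(\E A^2)^{1/2}$. We
write $\chi_S(z)=\prod_{i\in S}z_i$ and $f=\sum_S\hat f(S)\chi_S$ for the Fourier
expansion of $f:\sbits^m\to\R$. A \emph{$d$-junta} is a function of at most $d$
coordinates. For $\sigma\in\{-1,0,1\}^m$, the \emph{conjunction}
\[
 C_\sigma(z)=\prod_{i:\,\sigma_i\ne0}\frac{1+\sigma_iz_i}{2}
\]
is the indicator of a subcube. Its \emph{width} $|\sigma|$ is the number of nonzero
entries of $\sigma$. A \emph{conical $d$-junta} is a nonnegative combination of
conjunctions of width at most $d$. Every nonnegative $d$-junta is one.

\paragraph{Constraint satisfaction problems.}
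Throughout, $\Pi$ is a set of predicates $\sbits^k\to\{0,1\}$. An instance $\inst$
of $\maxpi_n$ is a nonempty list of constraints, each applying a predicate of $\Pi$
to $k$ distinct variables out of $n$. We write $\inst(\xi)$ for the fraction of
constraints that $\xi\in\sbits^n$ satisfies, and $\opt(\inst)=\max_\xi\inst(\xi)$.

Let $\inst_0$ be an instance on $m\le n$ variables and let $\pi:[m]\to[n]$ be
injective. The instance $\inst(\xi)=\inst_0(\xi_{\pi(1)},\dots,\xi_{\pi(m)})$ is
called a \emph{planted copy} of $\inst_0$. It has the same optimum as $\inst_0$.

\paragraph{Linear programming relaxations.}
An \emph{LP relaxation $\cL$ of size $R$} for $\maxpi_n$ assigns vectors
$\tilde\inst,\tilde\xi\in\R^D$ to all instances and assignments, in such a way
that $\inst(\xi)=\langle\tilde\inst,\tilde\xi\rangle$. It also specifies a
polyhedron $P\subseteq\R^D$ that contains every $\tilde\xi$ and is defined by $R$
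inequalities and any number of equations. The dimension $D$ is unrestricted. The
value of an instance is
$\cL(\inst)=\sup_{\zeta\in P}\langle\tilde\inst,\zeta\rangle$. A relaxation is a
\emph{$(c,s)$-approximation} if its value is at most $c$ on all instances with
optimum at most $s$.

We need the easy half of the factorization theorem \cite{Yan91,BFPS12,CLRS13}.

\begin{lemma}\label{lem:farkas}
If $\cL$ has size $R$, there are $\phi_1,\dots,\phi_R:\sbits^n\to\Rnn$ such that
whenever $\cL(\inst)\le c$, we have
$c-\inst=\alpha_0+\sum_{t=1}^R\alpha_t\phi_t$ for some
$\alpha_0,\dots,\alpha_R\ge0$.
\end{lemma}

\begin{proof}
Let $\phi_t(\xi)$ be the slack of the $t$-th inequality at $\tilde\xi$. The affine
function $c-\langle\tilde\inst,\cdot\rangle$ is nonnegative on the nonempty
polyhedron $P$. By Farkas' lemma, it agrees on $P$ with a nonnegative combination
of the slacks and the constant $1$. Evaluate at $\tilde\xi$.
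\end{proof}

\subsection{The Sherali--Adams hierarchy}

A \emph{$d$-local expectation} on $\sbits^m$ is a linear functional $\pE$ on real
functions such that $\pE1=1$, $\pE f\ge0$ for every nonnegative $d$-junta $f$, and
$\pE\chi_S=0$ for $|S|>d$. The last condition is a convention that extends $\pE$
beyond degree $d$. For $d\ge k$, the \emph{$d$-round value} $\sa_d(\inst)$ is the
maximum of $\pE\inst$ over all $d$-local expectations. It is at most $1$. On
$n\ge d$ variables this is an LP relaxation of size $2^d\binom nd$, with one
inequality for each conjunction of width $d$.

\begin{lemma}\label{lem:sa}
A $d$-local expectation satisfies $\pE C_\sigma\ge0$ if $|\sigma|\le d$, and
$\pE C_\sigma\ge-1$ for every $\sigma$.
\end{lemma}

\begin{proof}
The first claim is part of the definition. For $|S|\le d$, the functions
$1\pm\chi_S$ are nonnegative $d$-juntas. Hence $|\pE\chi_S|\le1$ for all $S$, and
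$C_\sigma$ is an average of functions $\pm\chi_S$.
\end{proof}

Call a predicate $\psi:\sbits^k\to\{0,1\}$ \emph{pairwise uniform} if
$\psi^{-1}(1)$ supports a distribution under which every two coordinates are
uniform on $\sbits^2$. Let $\Pi_\psi$ consist of the predicates obtained from
$\psi$ by negating inputs, and put $\rho_\psi=\E\psi$. The problems \maxsat{} and
\maxxor{} arise in this way, with $\rho_\psi=\frac78$ and $\frac12$.

\begin{theorem}[\cite{BGMT12}; see also \cite{Gri01,Sch08,BCK15}]\label{thm:gaps}
Let $\psi$ be pairwise uniform and $\e>0$. There is a $\delta>0$ such that for all
large $m$, some $\Pi_\psi$-instance $\inst_0$ on $m$ variables has
$\opt(\inst_0)\le\rho_\psi+\e$ and $\sa_{\lfloor\delta m\rfloor}(\inst_0)=1$.
\end{theorem}

\section{General LPs versus Sherali--Adams}\label{sec:LPs}

\begin{theorem}[Main]\label{thm:main}
Let $\inst_0$ be an instance of $\maxpi_m$, let $d\ge k$, and let $n\ge200m$. For
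every LP relaxation $\cL$ of size $R$ for $\maxpi_n$, some planted copy $\inst$ of
$\inst_0$ satisfies
\[
 \cL(\inst)\ \ge\ \sa_d(\inst_0)-\sqrt{R\,\Big(\frac{200m}{n}\Big)^{d+1}} .
\]
In particular, suppose that $\opt(\inst_0)\le s$ and $\sa_d(\inst_0)\ge c+\eta$
with $\eta>0$. Then every $(c,s)$-approximation for $\maxpi_n$ has size at least
$\eta^2\,(n/200m)^{d+1}$.
\end{theorem}

We record three consequences before turning to the proof. The first applies to LPs
of any size.

\begin{corollary}\label{cor:all}
Suppose that an LP of size $R\ge1$ is a $(c,s)$-approximation for $\maxpi_n$, and
let $\e>0$. Then for every $m\le n/400$ and every $d\ge\max\{k,\log_2(R/\e^2)\}$,
the $d$-round Sherali--Adams relaxation is a $(c+\e,s)$-approximation for
$\maxpi_m$.
\end{corollary}

\begin{proof}
If $\opt(\inst_0)\le s$, then Theorem~\ref{thm:main} gives
$\sa_d(\inst_0)\le c+\sqrt{R\,2^{-(d+1)}}\le c+\e$.
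\end{proof}

For instance, the lower bounds of $n^\gamma$ rounds for \maxcut{} in \cite{CMM09}
become size lower bounds of $2^{\Omega(n^\gamma)}$, with the same $\gamma$ and an
arbitrarily small loss in $c$.

In the polynomial range we get the exact order of growth. We state this for any
class of instances closed under taking planted copies, such as planar graphs or
graphs of bounded treewidth.

\begin{corollary}\label{cor:poly}
Let $\mathcal F$ be such a class, and fix $c$, $s$, and $d\ge k$. Suppose that
$d+1$ rounds of Sherali--Adams give a $(c,s)$-approximation on $\mathcal F$ and
that $d$ rounds do not. Then the smallest LP giving a $(c,s)$-approximation on the
$n$-variable members of $\mathcal F$ has size $\Theta(n^{d+1})$.
\end{corollary}

\begin{proof}
The upper bound is attained by $d+1$ rounds. For the lower bound, apply
Theorem~\ref{thm:main} to one fixed $\inst_0\in\mathcal F$ with
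$\opt(\inst_0)\le s$ and $\sa_d(\inst_0)>c$.
\end{proof}

\begin{corollary}\label{cor:exp}
Let $\psi$ be pairwise uniform and $0<\e<(1-\rho_\psi)/2$. The smallest LP giving a
$(1-\e,\rho_\psi+\e)$-approximation for $\Pi_\psi$-instances on $n$ variables has
size $2^{\Theta(n)}$.
\end{corollary}

\begin{proof}
Take $m=\lfloor n/400\rfloor$ and $d=\lfloor\delta m\rfloor$ in
Theorems~\ref{thm:gaps} and~\ref{thm:main}. The size is then at least
$\e^22^{\delta m}$. The $n$-round relaxation is exact and has size $2^n$.
\end{proof}

\subsection{Splitting one coordinate}\label{sec:one}

Let $b=2^\ell$ with $\ell\ge3$, and put
\[
 \lambda=\frac{b-1}{4}>1 .
\]
Let $H$ be the set of the $2b$ functions $h:\F_2^\ell\to\sbits$ of the form
$h(a)=\pm(-1)^{\langle\theta,a\rangle}$ with $\theta\in\F_2^\ell$. For uniform
$h\in H$ and $a\ne a'$,
\begin{equation}\label{eq:orth}
 \E_h h(a)=0,\qquad \E_h h(a)h(a')=0 .
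\end{equation}
Our gadget is defined on $X=\F_2^\ell\times H$, a set of size $2b^2$, by
\[
 g\big((a,h),(a',h')\big)=h(a')\,h'(a).
\]
Each side holds a pointer into the other side's table. In coordinates, $g$ is an
inner product on $2\ell$ bits, shifted by one further bit from each side. The
matrix of $g$ is symmetric, and by \eqref{eq:orth} its rows sum to zero.

In the next lemma, $C_0=1$ and $C_{\pm1}(z)=(1\pm z)/2$ are the conjunctions in one
variable. The maps $\Phi_j$ and $\Psi_j$ are not linear. What matters is that each
of them sees only one of the two functions.

\begin{lemma}\label{lem:one}
There are a finite set $J$, labels $\tau_j\in\{-1,0,1\}$, and maps
$\Phi_j,\Psi_j:\Rnn^X\to\Rnn$ for $j\in J$, such that the following hold for all
$A,B:X\to\Rnn$.
\begin{enumerate}
\item[(i)] For $z\in\sbits$,
\[
 \E\big[A(x)B(y)\bigm|g(x,y)=z\big]=\sum_{j\in J}\Phi_j(A)\,\Psi_j(B)\,C_{\tau_j}(z).
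\]
\item[(ii)] $\sum_{j}\lambda^{|\tau_j|}\Phi_j(A)^2\le\|A\|^2$ and
$\sum_{j}\lambda^{|\tau_j|}\Psi_j(B)^2\le\|B\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of the $b^2$ pairs of pointers $\omega=(a,a')$, define
\begin{align*}
 p_\omega&=\E_hA(a,h), & u_\omega&=\E_h\big[A(a,h)\,h(a')\big],\\
 q_\omega&=\E_{h'}B(a',h'), & v_\omega&=\E_{h'}\big[B(a',h')\,h'(a)\big].
\end{align*}
Since $A$ and $B$ are nonnegative, $|u_\omega|\le p_\omega$ and
$|v_\omega|\le q_\omega$. The event $g=z$ has probability $\frac12$, so
\begin{equation}\label{eq:mix}
 \E\big[A(x)B(y)\bigm|g(x,y)=z\big]=\E_{x,y}\big[A(x)B(y)(1+z\,g(x,y))\big]
 =\E_\omega\big[p_\omega q_\omega+z\,u_\omega v_\omega\big].
\end{equation}
By \eqref{eq:orth}, the constant $1$ and the $b$ functions $h\mapsto h(a')$ are
orthonormal on $H$. Apply Bessel's inequality to $A(a,\cdot)$ and average over $a$,
and do the same for $B$. This gives
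\begin{equation}\label{eq:bessel}
 \E_\omega\big[p_\omega^2+b\,u_\omega^2\big]\le\|A\|^2,\qquad
 \E_\omega\big[q_\omega^2+b\,v_\omega^2\big]\le\|B\|^2 .
\end{equation}

Write $t_+=\max\{t,0\}$. For real $p,q,u,v$ and $z\in\sbits$, we have
\begin{equation}\label{eq:split}
 pq+zuv=\frac12\sum_{\alpha=\pm1}(p+\alpha|u|)(q-\alpha|v|)
 +2\sum_{\alpha,\beta=\pm1}(\alpha u)_+(\beta v)_+\,C_{\alpha\beta}(z).
\end{equation}
Indeed, the first term on the right equals $pq-|uv|$ and the second equals
$|uv|+zuv$. Accordingly, we let $J$ contain six indices for each $\omega$:
\begin{align*}
 j&=(\omega,\alpha): & \tau_j&=0, &
 \Phi_j(A)&=\frac{p_\omega+\alpha|u_\omega|}{\sqrt2\,b}, &
 \Psi_j(B)&=\frac{q_\omega-\alpha|v_\omega|}{\sqrt2\,b};\\
 j&=(\omega,\alpha,\beta): & \tau_j&=\alpha\beta, &
 \Phi_j(A)&=\frac{\sqrt2\,(\alpha u_\omega)_+}{b}, &
 \Psi_j(B)&=\frac{\sqrt2\,(\beta v_\omega)_+}{b}.
\end{align*}
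All these values are nonnegative, and (i) follows from \eqref{eq:mix} and
\eqref{eq:split}. For (ii), we compute
\[
 \sum_j\lambda^{|\tau_j|}\Phi_j(A)^2
 =\E_\omega\big[p_\omega^2+u_\omega^2+4\lambda u_\omega^2\big]
 =\E_\omega\big[p_\omega^2+b\,u_\omega^2\big]\le\|A\|^2,
\]
using \eqref{eq:bessel}. The computation for $B$ is identical.
\end{proof}

\subsection{Rectangles vs.\ conjunctions}

For $x,y\in X^m$, write $g^m(x,y)=(g(x_1,y_1),\dots,g(x_m,y_m))$. For
$A,B:X^m\to\Rnn$ and $z\in\sbits^m$, put
\[
 \Acc_{A,B}(z)=\E\big[A(x)B(y)\bigm|g^m(x,y)=z\big].
\]
Under this conditioning the pairs $(x_i,y_i)$ remain independent, and the $i$-th
pair is uniform on $g^{-1}(z_i)$.

\begin{theorem}\label{thm:rect}
For all $m\ge0$ and all $A,B:X^m\to\Rnn$, there are weights $w_\sigma\ge0$, indexed
by $\sigma\in\{-1,0,1\}^m$, such that
\[
 \Acc_{A,B}=\sum_\sigma w_\sigma C_\sigma
 \qquad\text{and}\qquad
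 \sum_\sigma\lambda^{|\sigma|}w_\sigma\le\|A\|\,\|B\| .
\]
\end{theorem}

\begin{proof}
We use induction on $m$. For $m=0$, the functions $A$ and $B$ are numbers, and we
take the single weight $AB$.

For $m\ge1$, write $x=(x_1,x')$, $y=(y_1,y')$, and $z=(z_1,z')$. For $j\in J$,
define nonnegative functions on $X^{m-1}$ by
\[
 A_j(x')=\Phi_j\big(A(\cdot,x')\big),\qquad B_j(y')=\Psi_j\big(B(\cdot,y')\big).
\]
Apply Lemma~\ref{lem:one}(i) for each fixed $(x',y')$, and then average over the
pairs with $g^{m-1}(x',y')=z'$. We obtain
\[
 \Acc_{A,B}(z)=\sum_{j\in J}C_{\tau_j}(z_1)\,\Acc_{A_j,B_j}(z').
\]
Averaging Lemma~\ref{lem:one}(ii) over uniform $x'$ and over uniform $y'$ gives
\begin{equation}\label{eq:potential}
 \sum_j\lambda^{|\tau_j|}\|A_j\|^2\le\|A\|^2,\qquad
 \sum_j\lambda^{|\tau_j|}\|B_j\|^2\le\|B\|^2 .
\end{equation}

Let $w^j_{\sigma'}$ be the weights that the induction hypothesis provides for
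$(A_j,B_j)$, and set $w_{(\tau,\sigma')}=\sum_{j:\,\tau_j=\tau}w^j_{\sigma'}$. Then
$\Acc_{A,B}=\sum_\sigma w_\sigma C_\sigma$. Moreover,
\[
 \sum_\sigma\lambda^{|\sigma|}w_\sigma
 =\sum_j\lambda^{|\tau_j|}\sum_{\sigma'}\lambda^{|\sigma'|}w^j_{\sigma'}
 \le\sum_j\lambda^{|\tau_j|}\|A_j\|\,\|B_j\|\le\|A\|\,\|B\|,
\]
where the last step is Cauchy--Schwarz together with \eqref{eq:potential}.
\end{proof}

When we sum over the terms of a factorization, we pay only the square root of
their number. This accounts for the optimal exponent in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:sum}
Let $f:\sbits^m\to[0,1]$, and suppose that
\[
 f\big(g^m(x,y)\big)=A_0(x)+\sum_{t=1}^RA_t(x)B_t(y)\qquad\text{for all }x,y\in X^m,
\]
where all $A_t$ and $B_t$ are nonnegative. Then $f=\sum_\sigma w_\sigma C_\sigma$
with weights $w_\sigma\ge0$ that satisfy, for every $d\ge0$,
\[
 \sum_{|\sigma|>d}w_\sigma\le\sqrt R\;\lambda^{-(d+1)} .
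\]
\end{lemma}

\begin{proof}
Average the hypothesis over the pairs with $g^m(x,y)=z$. The rows of $g$ sum to
zero, so $x$ is uniform under this conditioning. Thus
$f=\E A_0+\sum_{t=1}^R\Acc_{A_t,B_t}$. Expanding each term by
Theorem~\ref{thm:rect}, we get nonnegative weights with
\[
 \sum_{|\sigma|>d}w_\sigma\le\lambda^{-(d+1)}\sum_{t=1}^R\|A_t\|\,\|B_t\| .
\]
We have $0\le A_t(x)B_t(y)\le1$ everywhere. For independent uniform $x$ and $y$,
it follows that
\[
 \sum_{t=1}^R\|A_t\|^2\|B_t\|^2=\E_{x,y}\sum_{t=1}^R\big(A_t(x)B_t(y)\big)^2
 \le\E_{x,y}\sum_{t=1}^RA_t(x)B_t(y)\le1 .
\]
By Cauchy--Schwarz, $\sum_{t}\|A_t\|\|B_t\|\le\sqrt R$.
\end{proof}

\subsection{Proof of the main theorem}

Let $b$ be the largest power of two with $2b^2m\le n$. Then $b^2>n/(8m)\ge25$, so
$b\ge8$ and
\begin{equation}\label{eq:lambda}
 \lambda^2\ge\Big(\frac{7b}{32}\Big)^2>\frac{49\,n}{8192\,m}>\frac{n}{200\,m}.
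\end{equation}
Identify $2b^2m$ of the $n$ variables with the set $[m]\times X$. For $x\in X^m$,
let $\inst_x$ be the planted copy of $\inst_0$ in which variable $i$ is placed at
$(i,x_i)$. For $y\in X^m$, let $\xi^y$ be the assignment that gives the value
$g(x_*,y_i)$ to the variable $(i,x_*)$, for all $i\in[m]$ and $x_*\in X$, and the
value $1$ to all remaining variables. Then
\[
 \inst_x(\xi^y)=\inst_0\big(g^m(x,y)\big).
\]

Put $c=\max_x\cL(\inst_x)$. If $c\ge\sa_d(\inst_0)$, there is nothing to prove.
Otherwise $\opt(\inst_0)\le c\le1$, so the function $f=c-\inst_0$ takes values in
$[0,1]$. Applying Lemma~\ref{lem:farkas} to each $\inst_x$ gives
\[
 f\big(g^m(x,y)\big)=\alpha_0(x)+\sum_{t=1}^R\alpha_t(x)\,\phi_t(\xi^y),
\]
with all factors nonnegative. Let $f=\sum_\sigma w_\sigma C_\sigma$ be the
expansion from Lemma~\ref{lem:sum}, and let $\pE$ be a $d$-local expectation with
$\pE\inst_0=\sa_d(\inst_0)$. By Lemma~\ref{lem:sa},
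\[
 c-\sa_d(\inst_0)=\pE f=\sum_\sigma w_\sigma\,\pE C_\sigma
 \ge-\sum_{|\sigma|>d}w_\sigma\ge-\sqrt R\;\lambda^{-(d+1)} .
\]
Together with \eqref{eq:lambda}, this proves the first assertion for the copy
$\inst_x$ attaining the maximum. The second follows because every planted copy has
optimum $\opt(\inst_0)$. \qed

\subsection{Nonnegative rank}

Theorem~\ref{thm:rect} does not refer to CSPs, and it yields lifting theorems for
arbitrary outer functions. Write $f\circ g^m$ for the matrix with entries
$f(g^m(x,y))$. The \emph{nonnegative rank} $\rank_+(M)$ is the least number of
nonnegative rank-one matrices that sum to $M$. For $f\ge0$, let $\deg_+(f)$ be the
least $d$ for which $f$ is a conical $d$-junta.

\begin{theorem}\label{thm:rank}
For every nonconstant $f:\sbits^m\to[0,1]$ and every $\eta\in(0,1]$,
\[
 \rank_+(f\circ g^m)\ \ge\ \eta^2\,\lambda^{2\deg_+(f+\eta)} .
\]
In particular, for the seven-bit gadget with $b=8$, the nonnegative rank is at
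least $\eta^2\,3^{\deg_+(f+\eta)}$.
\end{theorem}

\begin{proof}
Let $D=\deg_+(f+\eta)$ and $R=\rank_+(f\circ g^m)$. Note that $D\ge\deg f$.

Suppose first that $D>\deg f$. Take the expansion from Lemma~\ref{lem:sum}, and let
$e=\sum_{|\sigma|\ge D}w_\sigma C_\sigma$. Then $f-e$ is a conical $(D-1)$-junta,
so $\deg e\le D-1$. Each $C_\sigma$ is an average of signed characters, and so
$\sum_S|\hat e(S)|\le\sqrt R\,\lambda^{-D}$. If this sum were at most $\eta$, then
\[
 e+\eta=\Big(\eta-\sum_S|\hat e(S)|\Big)
 +\sum_{|S|\le D-1}\big(|\hat e(S)|+\hat e(S)\chi_S\big)
\]
would be a conical $(D-1)$-junta. The same would then be true of $f+\eta$, contrary
to the choice of $D$. Hence $\sqrt R>\eta\lambda^D$.

If $D=\deg f$, ordinary rank suffices. Let $G_S=\chi_S\circ g^m$. This is a tensor
product of $|S|$ copies of the matrix of $g$ and $m-|S|$ all-ones matrices. It is
symmetric, and $G_TG_S=0$ for $T\ne S$ because the rows of $g$ sum to zero. Choose
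$S$ with $|S|=D$ and $\hat f(S)\ne0$. Then $(f\circ g^m)\,G_S=\hat f(S)G_S^2$, so
$R\ge\rank(G_S)=\rank(g)^D$. The rows and columns of $g$ with $h(0)=h'(0)=1$ form a
Hadamard matrix of order $b^2$. Hence $R\ge b^{2D}\ge\lambda^{2D}$.
\end{proof}

\begin{remark}
If $\deg_+(f)=D$, then grouping terms by the value of $x$ on $D$ coordinates gives
$\rank_+(f\circ g^m)\le\binom mD|X|^D$. Since $\lambda^2\ge|X|/42$, the dependence
on the gadget size has the right exponent. The corresponding lower bound in
\cite{KMR17} is $|X|^{\Omega(\deg_+(f+\eta)-8\deg f)}$, and it requires
$|X|\ge m^C$ for some constant $C$ and $\eta\ge1/m$.
\end{remark}

Because the expansion in Theorem~\ref{thm:rect} is exact, it also preserves zeros.
This gives the nondeterministic lifting theorem of \cite{GLMWZ16} with a gadget of
constant size.

\begin{corollary}
Let $f:\sbits^m\to\{0,1\}$ be nonconstant, and let $W$ be the least width of a DNF
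for $f$. Covering the $1$-entries of $f\circ g^m$ by all-ones rectangles takes at
least $\lambda^W$ rectangles.
\end{corollary}

\begin{proof}
Choose $z\in f^{-1}(1)$ such that every conjunction $C_\sigma\le f$ with
$C_\sigma(z)=1$ has width at least $W$. Let $A$ and $B$ be the indicators of the
two sides of an all-ones rectangle. Then $\Acc_{A,B}$ vanishes on $f^{-1}(0)$, so
every conjunction with positive weight in Theorem~\ref{thm:rect} satisfies
$C_\sigma\le f$. It follows that $\Acc_{A,B}(z)\le\lambda^{-W}$. Over the
rectangles of a cover, these values sum to at least $1$.
\end{proof}

\section{Semidefinite programs}\label{sec:sdp}

An \emph{SDP relaxation of size $R$} is defined like an LP relaxation, except that
the feasible region is an affine section of the cone of $R\times R$ positive
semidefinite (PSD) matrices. A \emph{degree-$2d$ pseudo-expectation} is a linear
functional with $\pE1=1$, with $\pE f^2\ge0$ whenever $\deg f\le d$, and with
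$\pE\chi_S=0$ for $|S|>2d$. It satisfies $|\pE\chi_S|\le1$ for all $S$, as one sees
by expanding $(\chi_{S_1}\pm\chi_{S_2})^2$ for $|S_1|,|S_2|\le d$. Let
$\sos_{2d}(\inst)$ be the maximum of $\pE\inst$ over these functionals.

\begin{theorem}\label{thm:sdp}
Let $k\le d\le m$, $0\le s\le c\le1$, and $\eta>0$. Suppose that an instance
$\inst_0$ of $\maxpi_m$ has $\opt(\inst_0)\le s$ and $\sos_{2d}(\inst_0)\ge c+\eta$.
If $n\ge120\,m^3/d^2$, then the size $R$ of any SDP giving a $(c,s)$-approximation
for $\maxpi_n$ satisfies
\[
 R+1\ \ge\ \sqrt\eta\,\Big(\frac{n\,d^2}{120\,m^3}\Big)^{d/8}.
\]
\end{theorem}

The bound of \cite{KL26} has a better exponent when $n$ is very large compared to
$m$. The advantage of Theorem~\ref{thm:sdp} is that it is already exponential at
$n=O(m)$ when $d=\Omega(m)$.

\begin{corollary}\label{cor:sdp}
The $2^{\Omega(n)}$ lower bound of Corollary~\ref{cor:exp} holds for SDP
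relaxations as well.
\end{corollary}

\begin{proof}
By \cite[Corollary~1.3]{BCK15}, Theorem~\ref{thm:gaps} remains true with
$\sos_{2\lfloor\delta m\rfloor}$ in place of $\sa_{\lfloor\delta m\rfloor}$, for
some $\delta\in(0,1)$. Take $m=\lfloor\delta^2n/960\rfloor$ and
$d=\lfloor\delta m\rfloor$. For large $n$ we have $d\ge\delta m/2$, so
$nd^2/(120m^3)\ge2$ and $R+1\ge\sqrt\e\,2^{d/8}$.
\end{proof}

The proof of Theorem~\ref{thm:sdp} adapts the method of \cite{OAI26}, whose
potential is the squared Frobenius norm $\|\cdot\|_F^2$ of a weighted Gram matrix.
We replace the orthogonal splitting used there by a matrix square root, which
avoids losing a constant factor in each coordinate. We expect that
Corollary~\ref{cor:sdp} could also be derived from the smoothing theorem of
\cite{OAI26}.

In this section $b\ge2$ is any integer, and we use the index gadget. For a
matrix-valued function $Q$ on $(\sbits^b)^m$ and for $a\in[b]^m$, put
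\[
 Q^a(z)=\E\big[Q(\xi)\bigm|\xi_{i,a_i}=z_i\text{ for all }i\big].
\]

\begin{lemma}\label{lem:gram}
Let $\mu=\sqrt{b/2}$, and let $Q$ take values in the $r\times r$ PSD matrices. For
each $a\in[b]^m$ there is a PSD block matrix $(\Gamma^a_{S,T})_{S,T\subseteq[m]}$,
with blocks of size $r\times r$, such that
\[
 Q^a=\sum_{S,T}\chi_S\chi_T\,\Gamma^a_{S,T}
 \qquad\text{and}\qquad
 \E_a\sum_{S,T}\mu^{|S|+|T|}\,\|\Gamma^a_{S,T}\|_F^2\le\E_\xi\|Q(\xi)\|_F^2 .
\]
\end{lemma}

\begin{proof}
We use induction on $m$, for all $r$ at once. The case $m=0$ is trivial. For
$m\ge1$, write $\xi=(\xi_1,\xi')$, and fix $\xi'$ and $a_1$ for the moment. Let
$\bar Q=\E_{\xi_1}Q$ and $Q_{a_1}=\E_{\xi_1}[\xi_{1,a_1}Q]$. The average of $Q$
given $\xi_{1,a_1}=z_1$ is $\bar Q+z_1Q_{a_1}$, which is PSD. Define symmetric
matrices $U$ and $V$ by $U\pm V=(\bar Q\pm Q_{a_1})^{1/2}$. Then
\[
 \bar Q=U^2+V^2,\qquad Q_{a_1}=UV+VU,\qquad -U\preceq V\preceq U .
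\]

We need three estimates. First, $\|U^2\|_F\le\|\bar Q\|_F$, since
$\tr(U^2V^2)\ge0$. Second, since $U\succeq0$,
\[
 \|Q_{a_1}\|_F^2=2\|UV\|_F^2+2\|U^{1/2}VU^{1/2}\|_F^2\ge2\|UV\|_F^2 .
\]
Third, if $e$ is a unit eigenvector of $V$ with eigenvalue $\nu$, then
$\|Ue\|\ge e^{\mathsf T}Ue\ge|\nu|$, so $\|UVe\|^2\ge\nu^4$. Summing over an
eigenbasis gives $\|V^2\|_F\le\|UV\|_F$.

Now consider the $2r\times2r$ matrix
\[
 Q'_{a_1}(\xi')=\begin{pmatrix}U^2&\sqrt\mu\,UV\\ \sqrt\mu\,VU&\mu V^2\end{pmatrix}.
\]
It is PSD, being the Gram matrix of the columns of $(U,\ \sqrt\mu\,V)$. By the
three estimates and $\mu\ge1$,
\[
 \|Q'_{a_1}(\xi')\|_F^2\le\|\bar Q\|_F^2+\Big(\mu+\frac{\mu^2}2\Big)\|Q_{a_1}\|_F^2
 \le\|\bar Q\|_F^2+b\,\|Q_{a_1}\|_F^2 .
\]
Average over $a_1$, apply Bessel's inequality entrywise, and average over $\xi'$.
This yields
\begin{equation}\label{eq:sdpstep}
 \E_{a_1}\E_{\xi'}\|Q'_{a_1}(\xi')\|_F^2\le\E_\xi\|Q(\xi)\|_F^2 .
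\end{equation}
Moreover, $\bar Q+z_1Q_{a_1}=L^{\mathsf T}Q'_{a_1}(\xi')L$, where
$L=(I,\ z_1\mu^{-1/2}I)^{\mathsf T}$ does not depend on $\xi'$.

Apply the induction hypothesis to each function $Q'_{a_1}$. We obtain $2r\times2r$
blocks $\Gamma'_{S',T'}$ for $S',T'\subseteq\{2,\dots,m\}$. Cut each of them into
four $r\times r$ blocks, indexed by $(\alpha,\beta)\in\{0,1\}^2$. For
$S,T\subseteq[m]$, put $\alpha=|S\cap\{1\}|$ and $\beta=|T\cap\{1\}|$, and let
$\Gamma^a_{S,T}$ be $\mu^{-(\alpha+\beta)/2}$ times block $(\alpha,\beta)$ of
$\Gamma'_{S\setminus\{1\},T\setminus\{1\}}$. This is a congruence by a diagonal
matrix, so $\Gamma^a$ is PSD. The identity for $Q^a$ follows from the formula
involving $L$. The weighted sum of squared norms is the same for $\Gamma^a$ as for
$\Gamma'$, so the inequality follows from \eqref{eq:sdpstep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
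Put $r=R+1$. By \cite[Proposition~6.1]{LRS15}, there are $r\times r$ PSD matrices
with $c-\inst(\xi)=\tr(F(\inst)Q(\xi))$ for all $\xi$ and all $\inst$ with
$\opt(\inst)\le s$. These values lie in $[0,1]$, so the factors can be chosen with
operator norm at most $\sqrt r$ (see \cite{BDP15} and
\cite[Corollary~6.8]{FGPRT15}). Their Frobenius norms are then at most $r$.

Let $b=\lfloor n/m\rfloor\ge n/(2m)$. Identify $bm$ of the variables with
$[m]\times[b]$, and fix the others to $1$. For $a\in[b]^m$, let $\inst_a$ be the
planted copy of $\inst_0$ with variable $i$ at $(i,a_i)$. Then
$c-\inst_0(z)=\tr(F(\inst_a)Q^a(z))$ for all $a$ and $z$. Choose an $a$ for which
the weighted sum in Lemma~\ref{lem:gram} is at most $r^2$, and set
$G_{S,T}=\tr(F(\inst_a)\Gamma^a_{S,T})$. The matrix $G$ is PSD, and
\[
 c-\inst_0=\sum_{S,T}G_{S,T}\,\chi_S\chi_T,\qquad
 \sum_{S,T}\mu^{|S|+|T|}G_{S,T}^2\le r^4 .
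\]

The terms with $|S|,|T|\le d$ form a sum of squares of polynomials of degree at
most $d$. All other terms have $|S|+|T|>d$. Applying an optimal pseudo-expectation
and then Cauchy--Schwarz, we find that
\[
 \eta\le\sum_{|S|+|T|>d}|G_{S,T}|
 \le r^2\Big(\sum_{j>d}\binom{2m}{j}\mu^{-j}\Big)^{1/2}.
\]
Let $\theta=d/(2m)$. Then $(\mu\theta)^2\ge nd^2/(16m^3)\ge1$. Hence
$\mu^{-j}\le\theta^j(\mu\theta)^{-d}$ for $j>d$, and the last sum is at most
$(\mu\theta)^{-d}(1+\theta)^{2m}\le(\mathrm e/\mu\theta)^d$. We conclude that
\[
 r\ge\sqrt\eta\,\Big(\frac{\mu\theta}{\mathrm e}\Big)^{d/4}
 \ge\sqrt\eta\,\Big(\frac{nd^2}{16\,\mathrm e^2m^3}\Big)^{d/8},
\]
and $16\,\mathrm e^2<120$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} matches the size of Sherali--Adams up to a constant factor
when the hard instance is fixed, and up to a constant in the exponent when the
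number of rounds is linear. In between, a logarithmic factor in the exponent
remains. A problem that needs $n^\gamma$ rounds, with $0<\gamma<1$, gets the lower
bound $2^{\Omega(n^\gamma)}$, while the relaxation itself has size
$2^{\Theta(n^\gamma\log n)}$.

\begin{question}
Can the base $n/m$ in Theorem~\ref{thm:main} be replaced by $n/d$, or can an
asymmetric LP save this logarithmic factor?
\end{question}

Theorem~\ref{thm:sdp} is weaker than its linear counterpart when $d=o(m)$. Its
proof splits only one side of the factorization, and we do not have a matrix
version of \eqref{eq:split}.

\begin{question}
Does a constant gap for degree-$d$ sum-of-squares on $m$ variables force SDP size
$(n/Cm)^{\Omega(d)}$, for an absolute constant $C$?
\end{question}

Finally, Theorem~\ref{thm:rect} treats one rectangle at a time and does not use the
tree structure of a protocol. We do not know whether the same gadget lifts
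deterministic or randomized query complexity with only a constant-factor loss.

\end{document}
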